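\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epf}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\res}{\operatorname{Res}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ceff}{c_{\rm eff}}

\title{\bf Full field algebras, conformal blocks and rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

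\begin{document}
\maketitle

\begin{abstract}
We prove that a unitary modular invariant full field algebra has finitely
many primary fields if and only if its conformal weights are rational numbers
with bounded denominators. This is a converse to the theorem of Anderson and
Moore. More precisely, if there are infinitely many primary fields, then the
left weights accumulate from above at $(c^L-\ceff(V^L))/24$, where $V^L$ is
the left chiral algebra. No finiteness condition is imposed on the chiral
algebras. The proof rests on an inequality which bounds the dimensions of the
spaces of conformal blocks of a simple self-contragredient vertex operator
algebra of CFT type, on any smooth curve, by graded dimensions alone. In
particular, if the graded dimension of such an algebra satisfies Cardy's
formula with a positive constant $S$, then it has at most $S^{-4}$ irreducible
modules, and its vacuum blocks in genus $g$ have dimension at most $S^{-4g}$.
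\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Full field algebras were introduced by Huang and Kong \cite{HK1} as an
algebraic form of genus-zero conformal field theory in which both chiralities
are present. Kong \cite{Ko} identified the conformal full field algebras over
$V^L\otimes V^R$ carrying a nondegenerate invariant bilinear form with
commutative Frobenius algebras with trivial twist in a braided tensor
category. Their modular invariance was studied in \cite{HK2}. These results
start from finiteness hypotheses on the chiral algebras $V^L$ and $V^R$. The
most basic one is that each has only finitely many irreducible modules, so
that the theory has finitely many primary fields. Such a theory is called
\emph{rational}. The purpose of this work is to decide which theories are
rational when nothing is known in advance about their chiral algebras.

The name is explained by the following theorem of Anderson and Moore
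\cite{AM}. A related result is due to Vafa \cite{V}.

\begin{thm}\label{AM}
If the partition function of a modular invariant conformal field theory is a
finite sum of products of a holomorphic and an antiholomorphic function, then
the central charge and all conformal weights are rational numbers.
\end{thm}

It is natural to ask whether a rational spectrum forces the theory to be
rational. This is easy to check in examples such as the free boson on a
circle, but we have found no general result in the literature. We prove it for
all unitary theories, in a sharper form.

For a vertex operator algebra $V$, put
\[
Z_V(\beta)=\sum_{n\ge0}\dim V_n\,e^{-\beta n},\qquad
\ceff(V)=\frac{6}{\pi^2}\lim_{\beta\to0^+}\beta\log Z_V(\beta).
\]
The limit exists by Corollary \ref{cardy}. Let $F=\coprod F_{(h,\bar h)}$ be a
unitary modular invariant full field algebra with central charges $c^L,c^R$
(Definition \ref{def-F}). Let $V^L$ and $V^R$ consist of \emph{all} its
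holomorphic and antiholomorphic fields, respectively. Call $h$ a \emph{left
weight} if $F_{(h,\bar h)}\neq0$ for some $\bar h$, and put
\[
h_*=\frac{c^L-\ceff(V^L)}{24}.
\]

\begin{thm}\label{main}
The following conditions on $F$ are equivalent.
\begin{enumerate}
\item $F$ is a finite direct sum of irreducible $V^L\otimes V^R$-modules.
\item The partition function of $F$ is a finite sum of products of a
holomorphic and an antiholomorphic function.
\item The left weights are rational numbers with bounded denominators.
\item The set of left weights has no accumulation point in $\R$.
\item For some $\epsilon>0$, no left weight lies in $(h_*,h_*+\epsilon)$.
\item For each $g$, the dimensions of the spaces of vacuum conformal blocks of
$V^L$ on smooth curves of genus $g$ are finite and bounded.
\item $V^L$ has only finitely many inequivalent irreducible modules.
\end{enumerate}
\end{thm}

Thus rationality can be read off from the spectrum, and every irrational
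theory has infinitely many distinct left weights in every interval
$(h_*,h_*+\epsilon)$. Condition 6 is the kind of finiteness which Friedan and
Shenker \cite{FS} placed at the basis of rational conformal field theory.

Modular invariance shows that the left weights of states of large spin are
distributed according to a measure determined by $Z_{V^L}$. This is the
lightcone limit of the modular bootstrap \cite{CLWY}\cite{ACHMP}\cite{BOSW}.
It was used rigorously by Pal, Qiao and Rychkov \cite{PQR} to obtain
accumulation at $(c-1)/24$ for theories with $c>1$ and a twist gap, where the
chiral algebra is the Virasoro algebra and $Z_{V^L}$ is explicit. For an
unknown chiral algebra, this limit only turns condition 5 into an asymptotic
formula $Z_{V^L}(\beta)\sim Se^{\kappa/\beta}$ with $S>0$. The difficulty is to
deduce anything about modules from such a formula. This is done by our second
theorem, which does not involve unitarity.

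\begin{ass}\label{ass}
Every vertex operator algebra $V$ in this work is of CFT type and has a
nondegenerate invariant bilinear form. Equivalently, it is of CFT type, simple
and self-contragredient. We also assume that $Z_V(\beta)<\infty$ for all
$\beta>0$. We do not assume $C_2$-cofiniteness, finite generation or
semisimplicity.
\end{ass}

\begin{thm}\label{main2}
Put $S(V)=\limsup_{\beta\to0^+}Z_V(\beta)^2/Z_V(\beta/2)$. Then $S(V)\le1$. If
$S(V)>0$, then $V$ has at most $S(V)^{-4}$ inequivalent irreducible modules,
and its space of vacuum conformal blocks on any smooth projective curve of
genus $g$ has dimension at most $S(V)^{-4g}$.
\end{thm}

If $Z_V(\beta)\sim Se^{\kappa/\beta}$, then $S(V)=S$. Earlier finiteness
theorems for conformal blocks start from an algebraic condition on $V$, such as
$C_2$-cofiniteness \cite{Z}\cite{AN}\cite{DGT} or, in genus one, the
quasi-lisse condition \cite{AK}. The results which pass from modular
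invariance to rigidity or semisimplicity \cite{Mc}\cite{WY} also assume
$C_2$-cofiniteness. For modular conformal nets, Kawahigashi and Longo \cite{KL}
related the constant in Cardy's formula to the $\mu$-index. Ratios of graded
dimensions were studied as quantum dimensions in \cite{DJX}.

Theorem \ref{main2} follows from an inequality, Theorem \ref{ineq}, which holds
for every branched cover $f:X\to\PP^1$. We insert vectors of $V$ at all points
of a moving fiber and of a fixed fiber of $f$, and take the determinant of the
resulting matrix of correlation functions. The invariant bilinear form
determines its pole where the two fibers meet. At a branch point the matrix
factors through a graded space, and the graded dimension of this space bounds
the order of the determinant from below. Since a rational function has as many
zeros as poles, we obtain an inequality. The expansion at a branch point is the
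one which underlies permutation-twisted modules \cite{BDM}\cite{G2}, and the
count is in the spirit of the Pl\"ucker formulas.

Two limitations should be stated. We obtain the finiteness of the set of
irreducible modules assumed in \cite{Ko}, but we do not prove the reductivity
and cofiniteness conditions assumed there. We also leave open whether the bound
on the denominators in condition 3 can be dropped.

The paper is arranged as follows. Section 1 collects the properties of
correlation functions that we use. Section 2 proves the inequality. Section 3
deduces Theorem \ref{main2}, and Section 4 proves Theorem \ref{main}. The
passage from modules to conformal blocks on an elliptic curve is carried out in
the appendix. Sections 1--3 do not involve full field algebras.

Notation: $V_{\le m}=\coprod_{n\le m}V_n$. Modules are ordinary modules, that
is, they have finite-dimensional $L(0)$-eigenspaces and weights bounded below.
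An irreducible module is graded by level, $M=\coprod_{\ell\ge0}M(\ell)$ with
$M(0)\ne0$, and we put $Z_M(\beta)=\sum_\ell\dim M(\ell)e^{-\beta\ell}$. Curves
are smooth, connected and projective over $\C$.

\section{Correlation functions}

In this section, we prepare three tools: the nondegeneracy of the leading term
of the operator product expansion, the propagation of conformal blocks, and the
expansion of a correlation function at a ramification point.

\subsection{Invariant bilinear forms}

We normalize the invariant form by $(\one,\one)=1$ and use the convention of
\cite{FHL}:
\[
(Y(a,z)b,v)=\big(b,\,Y(e^{zL(1)}(-z^{-2})^{L(0)}a,z^{-1})v\big).
\]
Put $B(a,b)=(Y(a,1)b,\one)$. Since $V$ is of CFT type, for homogeneous $a,b$ we
have
\begin{equation}\label{ope}
Y(a,z)b=z^{-\wt a-\wt b}\big(B(a,b)\one+O(z)\big).
\end{equation}

\begin{lemma}\label{B}
For every $m$, the form $B$ is nondegenerate on $V_{\le m}$.
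\end{lemma}
\pf
By invariance,
\[
B(a,b)=\big(b,\,e^{L(-1)}e^{L(1)}(-1)^{L(0)}a\big)
=\big(e^{L(1)}b,\,e^{L(1)}(-1)^{L(0)}a\big).
\]
The operators $e^{L(1)}$ and $(-1)^{L(0)}$ are automorphisms of $V_{\le m}$.
The invariant form is nondegenerate on $V_{\le m}$, because distinct weight
spaces are orthogonal.
\epf

\subsection{Conformal blocks}

Let $X$ be a curve with distinct marked points $P_0,\dots,P_s$ and local
coordinates at these points. Attach $M_0=V$ to $P_0$ and irreducible modules
$M_1,\dots,M_s$ to the other points. The $1$-forms on
$X\setminus\{P_0,\dots,P_s\}$ with values in the vertex algebra bundle act on
$M_0\otimes\dots\otimes M_s$ by residues. A \emph{conformal block} is a linear
functional annihilated by this action. Up to isomorphism, the space of blocks
does not depend on the coordinates, and it does not change when further points
carrying $V$ are added. For $s=0$ we speak of \emph{vacuum blocks}.

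The following propagation theorem requires no finiteness condition on $V$; see
\cite[Chapters 9 and 10]{FB} and \cite{G1}.

\begin{thm}\label{prop}
Let $\lambda$ be a conformal block. For distinct unmarked points
$Q_1,\dots,Q_n$ with local coordinates $t_j$ vanishing at $Q_j$, there are
multilinear correlation functions
\[
\langle a_1(Q_1,t_1)\cdots a_n(Q_n,t_n);w_0,\dots,w_s\rangle_\lambda
\qquad(a_j\in V,\ w_i\in M_i),
\]
equal to $\lambda(w_0\otimes\dots\otimes w_s)$ for $n=0$, with the following
properties.
\begin{enumerate}
\item[\rm(C1)] They are symmetric in the insertions and holomorphic in the
$(Q_j,t_j)$. An insertion of $\one$ may be omitted.
\item[\rm(C2)] If $t=\rho(t')$, then $a(Q,t)$ may be replaced by
$(R_\rho a)(Q,t')$. Here $R_\rho$ depends only on $\rho$, and $R_\rho a$ is
$\rho'(0)^{-\wt a}a$ plus terms of lower weight. These terms are absent if
$\rho$ is linear.
\item[\rm(C3)] Let $p$ be one of the $P_i$ or $Q_j$, with coordinate $y$ and
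vector $w$. Suppose that $b_1,\dots,b_k\in V$ are inserted at points
$y=z_1,\dots,z_k$ close to $p$, with coordinates $y-z_j$. Then the correlation
function is the absolutely convergent sum over $\ell$ of the correlation
functions in which these insertions are removed and $w$ is replaced by the
level $\ell$ component of $Y(b_1,z_1)\cdots Y(b_k,z_k)w$. Each component is
regarded as a rational function of the $z_j$. Such expansions can be made at
several points at once.
\end{enumerate}
Conversely, a functional which has such correlation functions is a conformal
block.
\end{thm}

Multiplying correlation functions, we see that a tensor product of $n$
conformal blocks is a conformal block of $V^{\otimes n}$ with the modules
$M_i^{\otimes n}$.

Fix nonzero vectors $w_i\in M_i(0)$ for $1\le i\le s$. Let $r_d$ be the
dimension of the space of functionals on $V_{\le d}$ of the form
\[
v\mapsto\lambda(v\otimes w_1\otimes\dots\otimes w_s),
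\]
where $\lambda$ is a conformal block. A change of coordinates preserves
$V_{\le d}$ and rescales the $w_i$, so it does not affect $r_d$.

\begin{lemma}\label{sup}
The dimension of the space of conformal blocks is $\sup_d r_d$.
\end{lemma}
\pf
Suppose that $\lambda(v\otimes w_1\otimes\dots\otimes w_s)=0$ for all $v\in V$.
By (C3), every correlation function with these $w_1,\dots,w_s$ vanishes when
all $Q_j$ are close to $P_0$. By (C1) and (C2), it vanishes identically. Expand
it at $P_1,\dots,P_s$. Since $w_i$ generates $M_i$, we get $\lambda=0$. So
restriction is injective, and the lemma follows.
\epf

\subsection{Expansion at a ramification point}

\begin{lemma}\label{ram}
Let $p$ be a marked point with coordinate $y$, carrying $w\in M(\ell_0)$. Let
$\zeta=e^{2\pi i/k}$. Insert homogeneous vectors $a_1,\dots,a_k$ at the points
$y=\zeta^j\tau$, each with the local coordinate $y^k-\tau^k$. There are vectors
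$w^{(\ell)}\in M(\ell)$, depending only on $w$ and the $a_j$, such that for
small $\tau\ne0$ these insertions and $w$ may together be replaced by
\[
\sum_{\ell\ge0}\tau^{\,\ell-\ell_0-k\sum_j\wt a_j}\;w^{(\ell)}
\]
at $p$.
\end{lemma}
\pf
Put $\rho(t)=(1+t)^k-1$. For $z=\zeta^j\tau$ we have
$y^k-\tau^k=\tau^k\rho((y-z)/z)$. By (C2), the $j$-th insertion is the same as
the insertion of $\tau^{-k\wt a_j}z^{L(0)}R_\rho a_j$ with the coordinate
$y-z$. Now apply (C3) and the identity
\[
Y(\tau^{L(0)}a,\tau x)=\tau^{L(0)}Y(a,x)\tau^{-L(0)}.
\]
The assertion follows, with $w^{(\ell)}$ the level $\ell$ component of
\[
Y(\zeta^{L(0)}R_\rho a_1,\zeta)\,Y(\zeta^{2L(0)}R_\rho a_2,\zeta^2)\cdots
Y(\zeta^{kL(0)}R_\rho a_k,\zeta^k)\,w .
\]
\epf

By (C1), the lemma also applies at an unmarked point, with $M=V$ and $w=\one$.

\section{An inequality for conformal blocks}

In this section, we prove the inequality on which the rest of the paper
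depends. We keep the notation of Section 1.2. For $p\in X$, put $M_p=M_i$ if
$p=P_i$, and $M_p=V$ if $p$ is unmarked.

\begin{thm}\label{ineq}
Let $f:X\to\PP^1$ be a nonconstant holomorphic map, with ramification index
$k_p$ at $p$. For all $d\ge0$ and $\beta>0$,
\begin{equation}\label{ineq-eq}
r_d\;\le\;e^{\beta d}\prod_{p\in X}
\frac{Z_{M_p}(\beta/k_p)}{Z_V(\beta)^{k_p}}.
\end{equation}
\end{thm}

Only marked points and ramification points contribute to the product. We may
assume that it is finite and that $r_d>0$.

\subsection{The determinant}

Let $k$ be the degree of $f$. Let $\Sigma\subset\PP^1$ consist of the branch
values and the points $f(P_i)$. After composing $f$ with a M\"obius
transformation, we may assume that $0,\infty\notin\Sigma$. At each
$p\in f^{-1}(\Sigma)$ we use a coordinate $y$ with $y^{k_p}=f-f(p)$.

Let $1\le r\le r_d$. Choose homogeneous vectors $v_1,\dots,v_r\in V_{\le d}$
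and conformal blocks $\lambda_1,\dots,\lambda_r$ with
\begin{equation}\label{dual}
\lambda_j(v_i\otimes w_1\otimes\dots\otimes w_s)=\delta_{ij}.
\end{equation}
Fix $m\ge0$ and a homogeneous basis of $V$. Let $x_1,\dots,x_D$ be the tensor
products of $k$ basis vectors whose total weight is at most $m$. They form a
basis of $(V^{\otimes k})_{\le m}$. Put
\[
E=\sum_{\alpha=1}^D\wt x_\alpha,\qquad\text{so that }E\le mD.
\]

For $u\in\C\setminus\Sigma$, choose an ordering of the fiber $f^{-1}(u)$. Write
$x_\alpha[u]$ for the insertion of the $k$ factors of $x_\alpha$ at the $k$
points of this fiber, each with the local coordinate $f-u$. The ordering of
$f^{-1}(0)$ is fixed once and for all. For $u\notin\Sigma\cup\{0\}$, define a
square matrix of size $rD$ by
\begin{equation}\label{G}
G(u)_{(i,\alpha),(j,\gamma)}
=\big\langle x_\alpha[u]\;x_\gamma[0];\,v_i,w_1,\dots,w_s\big\rangle_{\lambda_j}.
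\end{equation}
Reordering $f^{-1}(u)$ permutes the rows. Hence $(\det G)^2$ is a single-valued
holomorphic function on $\C\setminus(\Sigma\cup\{0\})$. The expansions below
show that it is meromorphic on $\PP^1$. We write $\ord_b$ for half of its order
of vanishing at $b\in\PP^1$.

\subsection{Orders of vanishing}

\begin{lemma}\label{ord0}
We have $\ord_0=-2rE$ and $\ord_\infty\ge2rE$. In particular, $\det G$ is not
identically zero.
\end{lemma}
\pf
For small $u$, order $f^{-1}(u)$ compatibly with $f^{-1}(0)$, and apply (C3) at
the $k$ points of $f^{-1}(0)$. This replaces $x_\alpha[u]\,x_\gamma[0]$ by
$(Y(x_\alpha,u)x_\gamma)[0]$, where $Y$ is the vertex operator of
$V^{\otimes k}$. By (\ref{ope}) for $V^{\otimes k}$, (C1) and (\ref{dual}),
\[
\lim_{u\to0}u^{\wt x_\alpha+\wt x_\gamma}\,G(u)_{(i,\alpha),(j,\gamma)}
=\delta_{ij}\,B(x_\alpha,x_\gamma).
\]
The matrix on the right is invertible, by Lemma \ref{B} applied to
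$V^{\otimes k}$. This gives $\ord_0=-2rE$.

For large $u$, let $\tilde G(u)$ be defined as in (\ref{G}), but with the
coordinate $1/f-1/u$ at the points of $f^{-1}(u)$. It is holomorphic at
$u=\infty$, because $\infty\notin\Sigma$. The derivative of $f-u$ with respect
to the new coordinate is $-u^2$ at these points. By (C2), $G$ is obtained from
$\tilde G$ by a transformation of the rows which is triangular with respect to
the weight and has diagonal entries $(-u^{-2})^{\wt x_\alpha}$. So
$\det G=\pm u^{-2rE}\det\tilde G$.
\epf

For $b\in\Sigma$, put
\[
Z_b(\beta)=\prod_{p\in f^{-1}(b)}Z_{M_p}(\beta/k_p).
\]
Put $\delta_b=1$ if $b=f(P_0)$, and $\delta_b=0$ otherwise.

\begin{lemma}\label{ordb}
For $b\in\Sigma$ and $\beta>0$,
\[
\frac{\beta\,\ord_b}{rD}\;\ge\;
\log D-\beta m-\log Z_b(\beta)+\delta_b(\log r-\beta d).
\]
\end{lemma}
\pf
Grade $H_b=\bigotimes_{p\in f^{-1}(b)}M_p$ by giving
$\bigotimes_pM_p(\ell_p)$ the degree $\sum_p\ell_p/k_p$. Its graded dimension
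is $Z_b(\beta)$. Choose a homogeneous basis $\{\xi\}$ of $H_b$.

For $u$ close to $b$, apply Lemma \ref{ram} at every $p\in f^{-1}(b)$, with
$\tau^{k_p}=u-b$. The vectors $w_1,\dots,w_s$ have level $0$, and $v_i$ has
level $\wt v_i$. With
\[
n_{i,\alpha}=\wt x_\alpha+\delta_b\,\wt v_i/k_{P_0},
\]
we obtain
\[
G(u)_{(i,\alpha),(j,\gamma)}=(u-b)^{-n_{i,\alpha}}
\sum_\xi(u-b)^{\deg\xi}\;c_{(i,\alpha),\xi}\;R_{(i,\xi),(j,\gamma)}.
\]
The $c_{(i,\alpha),\xi}$ are constants. The number $R_{(i,\xi),(j,\gamma)}$ is
the correlation function of $\lambda_j$ with $\xi$ on the fiber over $b$, with
$x_\gamma[0]$, and with the original vectors at the marked points outside
$f^{-1}(b)$. It does not depend on $u$ or $\alpha$. It depends on $i$ only
through the vector $v_i$ at $P_0$. Hence it does not depend on $i$ if
$\delta_b=1$.

Let $\Xi$ be the set of all $\xi$ if $\delta_b=1$, and the set of all pairs
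$(i,\xi)$ if $\delta_b=0$. Give $(i,\xi)$ the degree of $\xi$. After
multiplying the row $(i,\alpha)$ by $(u-b)^{n_{i,\alpha}}$, the matrix $G(u)$
takes the form
\[
\sum_{\eta\in\Xi}(u-b)^{\deg\eta}A_\eta,
\]
where each $A_\eta$ is a constant matrix of rank at most one. By the
Cauchy--Binet formula, each term of its determinant involves $rD$
\emph{distinct} elements of $\Xi$. Therefore there is a subset $I\subset\Xi$
with $rD$ elements such that
\begin{equation}\label{CB}
\ord_b\;\ge\;\sum_{\eta\in I}\deg\eta-\sum_{i,\alpha}n_{i,\alpha}
\;\ge\;\sum_{\eta\in I}\deg\eta-rD(m+\delta_bd).
\end{equation}
By the convexity of the exponential function,
\[
\exp\Big(-\frac{\beta}{rD}\sum_{\eta\in I}\deg\eta\Big)
\le\frac1{rD}\sum_{\eta\in\Xi}e^{-\beta\deg\eta}
=\frac{Z_b(\beta)}{r^{\delta_b}D}.
\]
Take logarithms and substitute into (\ref{CB}).
\epf

\begin{prop}\label{micro}
For every $m\ge0$, with $D=\dim(V^{\otimes k})_{\le m}$,
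\[
r_d\le e^{\beta d}\prod_{b\in\Sigma}\frac{Z_b(\beta)}{De^{-\beta m}}.
\]
\end{prop}
\pf
Take $r=r_d$. The orders of a nonzero rational function add up to zero. Outside
$\Sigma\cup\{0,\infty\}$ the orders of $(\det G)^2$ are nonnegative. So Lemma
\ref{ord0} gives $\sum_{b\in\Sigma}\ord_b\le0$. Now sum the inequalities of
Lemma \ref{ordb}, noting that exactly one $\delta_b$ equals $1$.
\epf

\subsection{Tensor powers}

It remains to replace $De^{-\beta m}$ by $Z_V(\beta)^k$.

\medskip\noindent{\it Proof of Theorem \ref{ineq}.}\hspace{2ex}
Apply Proposition \ref{micro} to $V^{\otimes n}$, the modules
$M_i^{\otimes n}$, the vectors $w_i^{\otimes n}$ and the weight bound $nd$.
Tensor products of the blocks and vectors in (\ref{dual}) show that the left
side is at least $r_d^{\,n}$. Hence, for every $m$,
\begin{equation}\label{tensor}
r_d^{\,n}\le e^{n\beta d}\prod_{b\in\Sigma}
\frac{Z_b(\beta)^n}{\dim(V^{\otimes kn})_{\le m}\;e^{-\beta m}}.
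\end{equation}
The numbers $\dim(V^{\otimes kn})_j\,e^{-\beta j}/Z_V(\beta)^{kn}$, $j\ge0$,
form a probability distribution. Its mean is $Cn$, where
$C=-kZ_V'(\beta)/Z_V(\beta)$ is finite and independent of $n$. By Markov's
inequality, at least half of its mass lies in $j\le2Cn$. So there is an $m$
with
\[
\dim(V^{\otimes kn})_m\,e^{-\beta m}\ge\frac{Z_V(\beta)^{kn}}{2(2Cn+1)}.
\]
Use this $m$ in (\ref{tensor}), take $n$-th roots and let $n\to\infty$. We get
\[
r_d\le e^{\beta d}\prod_{b\in\Sigma}\frac{Z_b(\beta)}{Z_V(\beta)^k}.
\]
This is (\ref{ineq-eq}), since the indices $k_p$ in each fiber add up to $k$.
\epf

\section{Finiteness theorems}

In this section, we apply Theorem \ref{ineq} to particular covers and prove
Theorem \ref{main2}.

\subsection{Genus zero}

\begin{cor}\label{cardy}
For all $k\ge1$ and $\beta>0$, we have $Z_V(\beta)^k\le Z_V(\beta/k)$. In
particular $S(V)\le1$. The limit defining $\ceff(V)$ exists in $[0,\infty]$,
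and
\[
\dim V_n\le\exp\Big(2\pi\sqrt{\ceff(V)\,n/6}\Big)\qquad\text{for every }n\ge1.
\]
\end{cor}
\pf
Take $X=\PP^1$, $s=0$ and $f(y)=y^k$. The functional $(\one,\cdot)$ is a vacuum
block, so $r_0=1$. There are two ramification points, both of index $k$, and
(\ref{ineq-eq}) gives the first assertion.

Put $\psi(\beta)=\beta\log Z_V(\beta)$, so that $\psi(\beta)\le\psi(\beta/k)$.
If $\beta/(k+1)\le\beta'\le\beta/k$, then the monotonicity of $Z_V$ gives
$\psi(\beta')\ge\frac{k}{k+1}\psi(\beta)$. Hence $\psi(\beta')$ tends to
$\kappa=\sup\psi$ as $\beta'\to0$. Finally,
$\dim V_n\le e^{\beta n+\kappa/\beta}$ for all $\beta>0$, and we minimize over
$\beta$.
\epf

\begin{rema}
Take $X=\PP^1$ and $f$ the identity, and let $\beta\to0$. Then Theorem
\ref{ineq} and Lemma \ref{sup} bound the dimension of the space of conformal
blocks by $\liminf_{\beta\to0}\prod_iZ_{M_i}(\beta)/Z_V(\beta)$. For $s=3$ this
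bounds a fusion rule by a product of quantum dimensions, whenever these are
finite.
\end{rema}

\subsection{Higher genus}

\begin{thm}\label{genus}
For the vacuum blocks on a curve $X$ of genus $g$,
\begin{equation}\label{genus-eq}
r_d\le e^{\beta d}\Big(\frac{Z_V(\beta/2)}{Z_V(\beta)^2}\Big)^{4g}
\qquad(d\ge0,\ \beta>0).
\end{equation}
If $S(V)>0$, the space of vacuum blocks has dimension at most $S(V)^{-4g}$.
\end{thm}
\pf
There is a map $f:X\to\PP^1$ of degree $g+1$ whose ramification indices are at
most $2$ \cite[Proposition 8.1]{Fu}. By the Riemann--Hurwitz formula it has
$4g$ ramification points. So (\ref{genus-eq}) is a case of (\ref{ineq-eq}). Fix
$d$ and let $\beta\to0$ along a sequence which realizes $S(V)$. This gives
$r_d\le S(V)^{-4g}$, and Lemma \ref{sup} applies.
\epf

\subsection{Irreducible modules}

For homogeneous $v\in V$, let $o(v)$ be the mode of $Y(v,z)$ which preserves
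the weight, and extend $o$ linearly. Trace functions of modules are not known
to converge in our generality. The next proposition, proved in the appendix,
gets around this.

\begin{prop}\label{trace}
Let $M_1,\dots,M_r$ be irreducible modules, and let
$v_1,\dots,v_r\in V_{\le d}$ satisfy $\det\big(\tr_{M_j(0)}o(v_i)\big)\ne0$.
Then there is a curve of genus one whose vacuum blocks satisfy $r_d\ge r$.
\end{prop}

\begin{thm}\label{modules}
\begin{enumerate}
\item If $V$ has $r$ inequivalent irreducible modules, then its vacuum blocks
on some curve of genus one have dimension at least $r$. In particular,
$r\le S(V)^{-4}$ if $S(V)>0$.
\item If the lowest weights of the irreducible modules take infinitely many
values, then $Z_V(\beta)^2\le e\,\beta^{1/4}Z_V(\beta/2)$ for $0<\beta\le1$.
\end{enumerate}
\end{thm}
\pf
The spaces $M_j(0)$ are inequivalent finite-dimensional irreducible modules for
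Zhu's algebra \cite{Z}, so their characters are linearly independent. Hence
vectors $v_i$ as in Proposition \ref{trace} exist. Together with Theorem
\ref{genus}, this proves 1.

For 2, let $r=\lceil1/\beta\rceil$ and choose $r$ irreducible modules with
distinct lowest weights. Let $v_i$ be the $(i-1)$-th power of the conformal
vector for Zhu's product. Then $v_i\in V_{\le2r}$, and $o(v_i)$ acts on
$M_j(0)$ as $L(0)^{i-1}$. The determinant in Proposition \ref{trace} is a
nonzero multiple of a Vandermonde determinant. Since $2r\beta\le4$, the
inequality (\ref{genus-eq}) with $g=1$ and $d=2r$ gives
$1/\beta\le e^4\big(Z_V(\beta/2)/Z_V(\beta)^2\big)^4$.
\epf

Corollary \ref{cardy} and Theorems \ref{genus} and \ref{modules} together prove
Theorem \ref{main2}.

\begin{rema}
For a lattice vertex operator algebra the vacuum blocks in genus $g$ have
dimension $S(V)^{-2g}$. So the exponent $4g$ can be improved at most to $2g$.
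The hypothesis $S(V)>0$ does not imply $C_2$-cofiniteness. The simple affine
vertex operator algebra of $\mathfrak{sl}_2$ at level $-4/3$ has graded
dimension $\prod_{n\ge1}(1-q^{3n})^3(1-q^n)^{-3}$, so $S(V)=3^{-3/2}$. It is
not $C_2$-cofinite, since it has infinitely many irreducible weak modules
graded by the nonnegative integers \cite{AdM}.
\end{rema}

\section{Rationality of full field algebras}

In this section, we combine the results of Section 3 with modular invariance
and prove Theorem \ref{main}.

\subsection{Unitary modular invariant full field algebras}

\begin{defn}\label{def-F}
By a \emph{unitary modular invariant full field algebra} we mean a conformal
full field algebra $F=\coprod F_{(h,\bar h)}$ which is simple and unitary in
the sense of \cite{AMT}, and whose partition function
\[
Z_F(\tau)=\sum_{h,\bar h}\dim F_{(h,\bar h)}\;
q^{\,h-c^L/24}\,\bar q^{\,\bar h-c^R/24},\qquad q=e^{2\pi i\tau},
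\]
converges absolutely on the upper half plane and is invariant under
$SL(2,\Z)$.
\end{defn}

Apart from the stated properties of $Z_F$, we use only the following two.
\begin{enumerate}
\item[(F1)] $F_{(h,\bar h)}=0$ unless $h\ge0$, $\bar h\ge0$ and
$h-\bar h\in\Z$.
\item[(F2)] $V^L=\coprod_hF_{(h,0)}$ and $V^R=\coprod_{\bar h}F_{(0,\bar h)}$
are vertex operator algebras satisfying Assumption \ref{ass}. The space $F$ is
a direct sum of modules $M\otimes N$, with $M$ an irreducible $V^L$-module and
$N$ an irreducible $V^R$-module, and $h,\bar h$ are the two conformal weights.
\end{enumerate}
Property (F1), the equality $F_{(0,0)}=\C\one$ and the vertex operator algebra
structures on $V^L$ and $V^R$ are in \cite[Section 2.2]{AMT}. The invariant
form restricts nondegenerately to $V^L$ and $V^R$, since distinct weight spaces
are orthogonal. For fixed $\bar h$, the space $\coprod_hF_{(h,\bar h)}$ is a
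$V^L$-module, and it is completely reducible because orthogonal complements of
submodules are submodules. The same argument for $V^R$ on the multiplicity
spaces gives the decomposition in (F2). All these properties are symmetric in
left and right.

\subsection{The distribution of left weights}

Put $a=c^L/24$ and $\bar a=c^R/24$. For $t>0$, define a positive measure on
$[0,\infty)$ by
\[
\mu_t=e^{-4\pi^2\bar a/t}\sum_{h,\bar h}\dim F_{(h,\bar h)}\;
e^{-t(\bar h-\bar a)}\,\delta_h,
\]
where $\delta_h$ is the unit mass at $h$. The following is the lightcone limit
mentioned in the introduction.

\begin{prop}\label{mu}
As $t\to0$, the measures $\mu_t$ converge vaguely to a nonzero measure $\mu$.
The least point of its support is $h_*$. If we put
$\Phi(s)=\int e^{-s(h-h_*)}d\mu(h)$ and $s=4\pi^2/\beta$, then
\begin{equation}\label{ratio}
\frac{Z_{V^L}(\beta)^2}{Z_{V^L}(\beta/2)}
=e^{-3a\beta/2}\,\frac{\Phi(s)^2}{\Phi(2s)}.
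\end{equation}
\end{prop}
\pf
By (F1), the series
\[
Z(s,t)=\sum_{h,\bar h}\dim F_{(h,\bar h)}\,e^{-s(h-a)-t(\bar h-\bar a)}
\]
converges to a holomorphic function for $\operatorname{Re}s>0$ and
$\operatorname{Re}t>0$. It equals $Z_F(\tau)$ when $s=-2\pi i\tau$ and
$t=\bar s$. Hence the identity
\[
Z(s,t)=Z(4\pi^2/s,\,4\pi^2/t)
\]
holds for $t=\bar s$, and therefore everywhere. For $s>0$ and
$\beta=4\pi^2/s$, it reads
\[
\int e^{-s(h-a)}d\mu_t(h)
=\sum_{h,\bar h}\dim F_{(h,\bar h)}\,e^{-\beta(h-a)}\,e^{-4\pi^2\bar h/t}.
\]
As $t\to0$, the right side tends to $e^{a\beta}Z_{V^L}(\beta)$ by dominated
convergence, since only the terms with $\bar h=0$ survive. By the continuity
theorem for Laplace transforms \cite[XIII.1]{Fe}, the measures $\mu_t$ converge
vaguely to a measure $\mu$ with
\begin{equation}\label{laplace}
\int e^{-s(h-a)}d\mu(h)=e^{a\beta}Z_{V^L}(\beta).
\end{equation}
In particular $\mu\ne0$. Let $h_0$ be the least point of its support. The
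logarithm of the left side of (\ref{laplace}) is $s(a-h_0)+o(s)$ as
$s\to\infty$. So $\ceff(V^L)=24(a-h_0)$, that is, $h_0=h_*$. Now
(\ref{laplace}) says that $Z_{V^L}(\beta)=e^{-a\beta}e^{s(a-h_*)}\Phi(s)$,
which gives (\ref{ratio}).
\epf

\subsection{Proof of Theorem \ref{main}}

$1\Rightarrow2$. The character of $M\otimes N$ is the product of a holomorphic
and an antiholomorphic function.

$2\Rightarrow3$. The weights are rational by Theorem \ref{AM}. It remains to
see that they lie in finitely many classes modulo $\Z$. By analytic
continuation, the functions $Z(\cdot,t)$, $t>0$, span a finite-dimensional
space. Taking successive leading terms as $t\to\infty$, we see that this space
contains the function
\[
s\mapsto\sum_h\dim F_{(h,\bar h)}\,e^{-s(h-a)}
\]
for every $\bar h$. By (F1), this function involves only $h\in\bar h+\Z$. So
nonzero functions of this form which belong to distinct classes modulo $\Z$ are
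linearly independent.

$3\Rightarrow4$ and $4\Rightarrow5$ are clear.

$5\Rightarrow6$. Every $\mu_t$ vanishes on the open interval
$(h_*,h_*+\epsilon)$, and hence so does $\mu$. By Proposition \ref{mu}, $h_*$
is then an isolated point of the support of $\mu$, so $\mu(\{h_*\})>0$. Since
$\Phi(s)\to\mu(\{h_*\})$ as $s\to\infty$, formula (\ref{ratio}) gives
\[
S(V^L)=\mu(\{h_*\})>0 .
\]
Now apply Theorem \ref{genus}.

$6\Rightarrow7$. This is part 1 of Theorem \ref{modules}.

$7\Rightarrow1$. By (F2), the left weights lie in finitely many classes modulo
$\Z$. By (F1), so do the right weights. Hence the right weights have no
accumulation point. The implications
$4\Rightarrow5\Rightarrow6\Rightarrow7$, with left and right exchanged, show
that $V^R$ also has only finitely many irreducible modules. So only finitely
many inequivalent modules $M\otimes N$ occur in $F$. Each occurs with finite
multiplicity, because the spaces $F_{(h,\bar h)}$ are finite-dimensional.
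\epf

\subsection{Consequences}

\begin{cor}
Two unitary modular invariant full field algebras with the same partition
function are both rational or both irrational. If $V^L$ has finitely many
irreducible modules, then so has $V^R$.
\end{cor}
\pf
Condition 2 of Theorem \ref{main} involves only the partition function, and
condition 1 is symmetric in left and right.
\epf

The measure $\mu$ separates the two cases quantitatively.

\begin{cor}\label{edge}
If $F$ is rational, then $\mu(\{h_*\})=S(V^L)>0$. If $F$ is irrational, then
there is a constant $C$ such that
\[
0<\mu([h_*,h_*+\epsilon])\le C\epsilon^{1/4}
\]
for all small $\epsilon>0$. In that case there are nonzero spaces
$F_{(h_n,\bar h_n)}$ with $h_n$ strictly decreasing to $h_*$ and
$\bar h_n-h_n\to\infty$.
\end{cor}
\pf
The rational case was shown in the proof of $5\Rightarrow6$. Suppose that $F$
is irrational. The lowest weights of the irreducible $V^L$-modules take
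infinitely many values, since otherwise condition 4 would hold. The function
$\Phi$ is nonincreasing. So (\ref{ratio}) and part 2 of Theorem \ref{modules}
give
\[
\Phi(s)\le\Phi(s)^2/\Phi(2s)\le C's^{-1/4}
\]
for large $s$. Now use $\mu([h_*,h_*+\epsilon])\le e\,\Phi(1/\epsilon)$. The
lower bound holds because $h_*$ lies in the support of $\mu$. The last
assertion follows from the failure of condition 5, because only finitely many
spaces $F_{(h,\bar h)}$ with bounded $h+\bar h$ are nonzero.
\epf

\begin{rema}
If $V^L$ is the Virasoro vertex operator algebra with $c^L>1$, then
$\ceff(V^L)=1$, and we recover the accumulation point $(c^L-1)/24$. For a free
boson on a circle of irrational squared radius, $h_*=0$ and the mass in
Corollary \ref{edge} is of order $\epsilon^{1/2}$. In general $h_*\ge0$, so
$\ceff(V^L)\le c^L$. By Corollary \ref{cardy}, the space of holomorphic fields
of spin $n$ in any such theory has dimension at most
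$\exp(2\pi\sqrt{c^Ln/6})$.
\end{rema}

\appendix
\section{The proof of Proposition \ref{trace}}

In this appendix, we turn formal trace functions into conformal blocks on a
complex elliptic curve.

Put $Y[a,z]=Y(e^{zL(0)}a,e^z-1)$. By \cite{Z}, this defines a vertex operator
algebra $\tilde V$ on the vector space $V$. It is isomorphic to $V$, and
$\tilde V_{\le d}=V_{\le d}$. So it suffices to construct blocks of $\tilde V$.
Put
\[
T_j(v)=\sum_{\ell\ge0}\tr_{M_j(\ell)}o(v)\;q^\ell\in\C[[q]],
\]
and extend $T_j$ linearly over $\C[[q]]$. Let
\[
\wp(z)=z^{-2}+\sum_{n\ge2}(2n-1)E_{2n}\,z^{2n-2},\qquad
E_{2n}=-\frac{B_{2n}}{(2n)!}+\frac{2}{(2n-1)!}
\sum_{l\ge1}\frac{l^{2n-1}q^l}{1-q^l},
\]
where the $B_{2n}$ are the Bernoulli numbers. This is the Weierstrass series
with invariants $g_2=60E_4$ and $g_3=140E_6$, and
$g_2^3-27g_3^2=q+\cdots$ is nonzero.

Zhu's recursion formulas \cite{Z} (see also \cite{DLM}) give
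\begin{equation}\label{zhu}
T_j\big(\res_z\varphi(z)\,Y[a,z]v\big)=0\qquad(a,v\in V)
\end{equation}
for $\varphi=1$ and $\varphi=\wp$. These are identities of formal series in
$q$. They follow from the Jacobi identity and the cyclicity of traces between
finite-dimensional weight spaces, and they need no finiteness condition on $V$.
The derivative of $Y[a,z]$ is again a vertex operator of $\tilde V$, so
(\ref{zhu}) also holds when $\varphi$ is any derivative of $\wp$.

Choose a homogeneous basis of $V$. Let $K_0\subset\C$ be a countable subfield
which contains the structure constants of $V$ in this basis, the coordinates of
the $v_i$, and all coefficients of the series $T_j(v)$ for basis vectors $v$.
It then contains the structure constants of $Y[\cdot,z]$ as well. Let
$K\subset K_0((q))$ be the field generated over $K_0$ by these series and the
$E_{2n}$. It is countable. Since $\C$ is algebraically closed and has
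uncountable transcendence degree over $K_0$, there is an embedding
$\iota:K\to\C$ which is the identity on $K_0$.

We have $\iota(g_2)^3-27\iota(g_3)^2\neq0$, and the coefficients of a
Weierstrass series are polynomials in $g_2,g_3$ with rational coefficients.
Hence $\iota(\wp)$ is the Laurent series of the Weierstrass function of a
lattice $\Gamma\subset\C$.

Define $\lambda_j(v)=\iota(T_j(v))$ for basis vectors $v$, and extend linearly.
For basis vectors $a,v$, the identity (\ref{zhu}) is a finite linear relation
with coefficients in $K$. Applying $\iota$, we get
\[
\lambda_j\big(\res_z\varphi(z)\,Y[a,z]v\big)=0
\]
whenever $\varphi$ is $1$, $\iota(\wp)$ or a derivative of $\iota(\wp)$. These
functions span the meromorphic functions on $X=\C/\Gamma$ with poles only at
$0$. The translation invariant coordinate $z$ trivializes both the vertex
algebra bundle and the canonical bundle of $X$. So the last identity says
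exactly that $\lambda_j$ is a vacuum block of $\tilde V$ on $X$, with $P_0=0$.

Finally, $\det(T_j(v_i))\in K$ is nonzero, because its constant term is
$\det(\tr_{M_j(0)}o(v_i))$. Therefore
$\det(\lambda_j(v_i))=\iota(\det(T_j(v_i)))\ne0$, and $r_d\ge r$.
\epf

\end{document}
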